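# A p-adic Haemers bound and exponential superadditivity of Shannon capacity

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a new upper bound on the Shannon capacity $\Theta$ of a graph, obtained by weighting the rank of a matrix $p$-adically. On explicit vertex-transitive graphs with $n$ vertices it gives $\Theta\le 2^{O((\log\log n)^2)}$. On the same graphs the Lovász number, the fractional Haemers bounds over all fields, and all interpolations between them are at least $\sqrt n/2$.

We also construct, for every large $k$, two graphs of capacity $k$ whose disjoint union has capacity at least $2^{0.8\sqrt k}$. The previous record, due to Alon (1998), was quasi-polynomial in $k$.

As an application, $O(\log m)$ graphs of OR-capacity at least $m$ can have a categorical product of OR-capacity $(\log m)^{2+o(1)}$ or less.

## 1. Introduction

Write $\alpha$ for the independence number, $\boxtimes$ for the strong product and $+$ for disjoint union. The Shannon capacity of a graph is $\Theta(G)=\sup_r\alpha(G^{\boxtimes r})^{1/r}$ [12]. We write $\log$ for $\log_2$ and $h$ for binary entropy.

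A matrix indexed by $V(G)$ *fits* $G$ if it has unit diagonal and vanishes on distinct non-adjacent pairs. Let $\operatorname{minrk}_{\mathbb F}(G)$ be the least rank of a fitting matrix over the field $\mathbb F$.

Zeiss [14] recently disproved Hedetniemi's conjecture for Shannon capacity. His upper bounds interpolate between the bounds of Lovász and Haemers, and his asymptotic lower bound adapts Alon's construction for disjoint unions. This paper goes beyond both tools.

### 1.1 Previous results

**Upper bounds.** The two classical bounds are Lovász's $\Theta\le\vartheta$ [10] and Haemers' $\Theta\le\operatorname{minrk}_{\mathbb F}$ [8]. The fractional Haemers bound $\mathcal H_f^{\mathbb F}$ is multiplicative under $\boxtimes$ and satisfies $\Theta\le\mathcal H_f^{\mathbb F}\le\operatorname{minrk}_{\mathbb F}$ [4, 5].

A *spectral point* is a normalized graph parameter that is additive under $+$, multiplicative under $\boxtimes$, and monotone under homomorphisms of complements. Zuiddam [15] proved that $\Theta(G)$ is the minimum of $\varphi(G)$ over all spectral points $\varphi$. The known spectral points are:

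1. $\vartheta$, and points that dominate it: the fractional clique cover number, the complemented projective rank (see [9]), and the Rényi points of [11];
2. the fractional Haemers bounds and their tracial version [7], which lies between $\alpha$ and $\operatorname{minrk}_{\mathbb C}$;
3. Vrana's interpolations between these [13].

To my knowledge, it had not been ruled out that these points already determine $\Theta$ on every graph. (A recent bound for the entanglement-assisted capacity [16] can also beat $\vartheta$. We make no comparison with it.)

**Disjoint unions.** Shannon conjectured that $\Theta(G+H)=\Theta(G)+\Theta(H)$. Alon [1] disproved this with graphs satisfying $\Theta(G),\Theta(H)\le k$ and
$$\Theta(G+H)\ge k^{\Omega(\log k/\log\log k)}.$$
He asked how large $\Theta(G+H)$ can be in terms of $k$, and whether it is bounded at all [1, 2]. I know of no improvement on his lower bound.

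**Categorical products.** The OR-capacity is $C(G)=\Theta(\overline G)$. Zeiss [14, Theorem 3] found two graphs of OR-capacity at least $m$ whose categorical product has OR-capacity at most $\exp((\log m)^{1/2+o(1)})$.

### 1.2 New results

For a prime $p$, let $\mathbb Z_{(p)}$ be the ring of rationals whose denominator is prime to $p$.

**Theorem A ($p$-adic Haemers bound).** Suppose that a finite sum $M=\sum_i p^{e_i}a_ib_i^{\mathsf T}$ fits $G$, where $e_i\in\mathbb Z$ and $a_i,b_i$ are vectors over $\mathbb Z_{(p)}$. Then
$$\Theta(G)\le\sum_i t^{e_i}\qquad\text{for every }0<t\le1 .$$

At $t=1$ this is Haemers' bound over $\mathbb Q$. If all $e_i\ge0$, letting $t\to0$ gives Haemers' bound over $\mathbb F_p$. Intermediate values of $t$ can be far better than both ends.

**Theorem B.** Let $w$ and $d$ be powers of two with $4\le w<d$, and put $n=2^d$. Let $G$ be the graph on $\{0,1\}^d$ in which two words are adjacent when their Hamming distance is divisible by $w$ but not by $d/w$. Then:

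1. $\Theta(G)\le 2^{3w^2(\log\log n)^2}$.
2. $\vartheta(G)\ge\sqrt n/2$.
3. For every field $\mathbb F$, every submultiplicative parameter $\varphi$ with $\alpha\le\varphi\le\operatorname{minrk}_{\mathbb F}$ satisfies $\varphi(G)\ge n^{1-h(1/w)}$.

For $w=16$, every spectral point listed in Section 1.1, and every pointwise limit of such points, is at least $\sqrt n/2$ on $G$.

So the known spectral points do not determine the Shannon capacity, even up to a quasi-polynomial loss. By Zuiddam's theorem there are spectral points outside their closed convex hull.

**Theorem C (exponential superadditivity).** The following hold for all sufficiently large $k$.

1. There are explicit graphs with $\Theta(G)=\Theta(H)=k$ and
$$\Theta(G+H)\ge2^{0.8\sqrt k},\qquad \Theta(G\boxtimes H)\ge2^{1.6\sqrt k}.$$
2. For each fixed $s\ge2$, there are $s$ graphs of capacity $k$ whose disjoint union has capacity at least $2^{(0.8/s)k^{1-1/s}}$.
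3. There are $O(\log k)$ graphs of capacity $k$ whose disjoint union has capacity at least $2^{k/\log k}$.

Thus two channels that each carry $R$ bits per use without error can together carry more than $2^{R/2}$ bits per use.

**Theorem D.** For every sufficiently large $m$ there are $\lceil\log m\rceil+1$ graphs, each of OR-capacity at least $m$, whose categorical product has OR-capacity $O((\log m\,\log\log m)^2)$.

**What is not proved.** Theorem C does not decide whether $\Theta(G+H)$ is bounded by some function of $k$. Theorem D uses a growing number of factors, so it neither improves Zeiss's two-factor bound nor settles his weak Hedetniemi conjecture.

## 2. The p-adic bound

Fix a prime $p$ and $0<t\le1$. For a rational matrix $M$, define
$$\rho_t(M)=\inf\Big\{\sum_i t^{e_i}\ :\ M=\sum_i p^{e_i}a_ib_i^{\mathsf T}\Big\}.$$
The infimum is over finite decompositions with $e_i\in\mathbb Z$ and vectors $a_i,b_i$ over $\mathbb Z_{(p)}$.

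**Lemma 2.1.**

1. $\rho_t(M+M')\le\rho_t(M)+\rho_t(M')$ and $\rho_t(M\otimes M')\le\rho_t(M)\rho_t(M')$.
2. Passing to a submatrix does not increase $\rho_t$.
3. If $N$ has entries in $\mathbb Z_{(p)}$ and $e\in\mathbb Z$, then $\rho_t(p^eN)\le t^e\operatorname{rank}_{\mathbb Q}N$.
4. $\rho_t(I_n)\ge n$.

*Proof.* For (1) and (2), add, tensor or restrict decompositions.

For (3), note that $\mathbb Z_{(p)}$ is a principal ideal domain. So the columns of $N$ generate a free module of rank $\operatorname{rank}_{\mathbb Q}N$. Expanding the columns in a basis of this module gives the decomposition.

For (4), write a decomposition of $I_n$ as $I_n=A\operatorname{diag}(p^{e_i})B^{\mathsf T}$. The Cauchy–Binet formula gives
$$1=\sum_{|S|=n}p^{e(S)}\det A_S\det B_S,\qquad e(S)=\sum_{i\in S}e_i,$$
where $A_S$ and $B_S$ consist of the columns indexed by $S$. These determinants lie in $\mathbb Z_{(p)}$, and $1\notin p\mathbb Z_{(p)}$. Hence some $n$-set $S$ has $e(S)\le0$. By the arithmetic–geometric mean inequality,
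$$\sum_i t^{e_i}\ge\sum_{i\in S}t^{e_i}\ge n\,t^{e(S)/n}\ge n.\qquad\blacksquare$$

*Proof of Theorem A.* An independent set of $G^{\boxtimes r}$ indexes an identity submatrix of $M^{\otimes r}$. Lemma 2.1 therefore gives $\alpha(G^{\boxtimes r})\le\rho_t(M)^r$, so $\Theta(G)\le\rho_t(M)$. $\blacksquare$

The next lemma shows that a low-rank matrix over $\mathbb F_p$ can be used at a value of $t$ that is only polynomially small in its rank. Raising a modulus from $p$ to $p^e$ by a polynomial of degree linear in $e$ is an idea familiar from circuit complexity [3].

**Lemma 2.2.** Suppose $\operatorname{minrk}_{\mathbb F_p}(G)\le k$, and put $K=2(k+1)^p$. Then some integer matrix $N$ fits $G$ and satisfies $\rho_{1/K}(N)\le K$.

*Proof.* Choose $u_x,v_x\in\{0,\dots,p-1\}^k$ such that the matrix $z_{xy}=u_x\cdot v_y$ fits $G$ modulo $p$. Let $f(z)\in\{0,\dots,p-1\}$ be the residue of $z$ modulo $p$. Then $N_{xy}=f(z_{xy})$ fits $G$ over $\mathbb Z$.

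Let $E$ be the shift operator on functions $\mathbb Z\to\mathbb Z$, and let $\Delta=E-1$. For integers $z\ge0$, Newton's formula gives
$$f(z)=\sum_{j\ge0}c_j\binom zj,\qquad c_j=(\Delta^jf)(0).$$
We have $(E-1)^p\equiv E^p-1\pmod p$. So $\Delta^p$ maps each $p$-periodic integer function to $p$ times another such function. It follows that $p^e\mid c_j$ whenever $j\ge ep$.

Grouping the terms with $ep\le j<(e+1)p$ gives a finite sum
$$N=\sum_{e\ge0}p^eN_e$$
with integer matrices $N_e$. Each row of $N_e$ is a polynomial of degree less than $(e+1)p$ in the $k$ coordinates of $v_y$. Hence
$$\operatorname{rank}_{\mathbb Q}N_e\le(k+1)^{(e+1)p}=(K/2)^{e+1}.$$
By Lemma 2.1,
$$\rho_{1/K}(N)\le\sum_{e\ge0}K^{-e}(K/2)^{e+1}=K.\qquad\blacksquare$$

This lets us combine rank bounds in characteristic $p$ and characteristic $0$.

**Proposition 2.3.** Suppose $\operatorname{minrk}_{\mathbb F_p}(G)\le k$. Suppose also that a rational matrix $M$ of rank $\ell$ fits $H$, and that $p^bM$ has entries in $\mathbb Z_{(p)}$. Then
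$$\Theta(G\boxtimes H)\le\ell K^{b+1},\qquad K=2(k+1)^p.$$

*Proof.* Take $N$ from Lemma 2.2. Then $N\otimes M$ fits $G\boxtimes H$. Lemma 2.1(3) gives $\rho_{1/K}(M)\le\ell K^b$, so $\rho_{1/K}(N\otimes M)\le\ell K^{b+1}$. Now apply Theorem A. $\blacksquare$

## 3. Proof of Theorem B

Put $D=d/w$, and let $z=z(x,y)$ denote Hamming distance. We use two standard facts.

**(F1)** If $g\in\mathbb Q[z]$ has degree at most $j$, then the matrix $g(z(x,y))$ has rank at most $\sum_{i\le j}\binom di\le(d+1)^j$. Indeed, each row is a multilinear polynomial in $y$ of degree at most $j$. If the entries lie in $\mathbb Z_{(q)}$ for a prime $q$, the same bound holds after reduction modulo $q$.

**(F2)** If $u$ is a power of two and $z\ge0$ is an integer, then $\binom{z-1}{u-1}$ is odd exactly when $u\mid z$. For $z\ge1$ this is Lucas' theorem, and for $z=0$ the value is $\pm1$.

### The upper bound

Let $G'$ join distinct words when $w\mid z$, and let $G''$ join distinct words when $D\nmid z$. Then $G$ is the subgraph of $G'\boxtimes G''$ induced on the pairs $(x,x)$. So $\Theta(G)\le\Theta(G'\boxtimes G'')$.

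By (F2), the matrix $\binom{z-1}{w-1}$ fits $G'$ over $\mathbb F_2$. By (F1), its rank is at most $(d+1)^{w-1}<d^w$. We may therefore take $p=2$, $k=d^w-1$ and $K=2d^{2w}$ in Proposition 2.3.

The rational matrix
$$M_{xy}=\prod_{j=1}^w\Big(1-\frac{z(x,y)}{jD}\Big)$$
fits $G''$. Its rank is $\ell\le(d+1)^w\le K$. The matrix $w!\,D^wM$ has integer entries, and the exponent of $2$ in $w!\,D^w$ is
$$b=w-1+w(\log d-\log w)\le w\log d-2.$$
Proposition 2.3 now gives
$$\Theta(G)\le K^{b+2}\le(2d^{2w})^{w\log d}\le2^{3w^2(\log d)^2}.$$
Since $d=\log n$, this proves (1).

### The Lovász number

By [10, Theorem 4], $\vartheta(G)$ is the maximum of $\mathbf 1^{\mathsf T}B\mathbf 1$ over positive semidefinite matrices $B$ of trace one that vanish on the edges of $G$.

For $\zeta\in\mathbb C$, let
$$Z_\zeta=\big(\zeta^{z(x,y)}\big)_{x,y}=\begin{pmatrix}1&\zeta\\ \zeta&1\end{pmatrix}^{\otimes d}.$$
Here $Z_1=J$ is the all-ones matrix, $Z_{-1}$ is positive semidefinite, and $Z_{\pm i}$ have operator norm $\sqrt n$. The indicator matrix $A$ of the condition $z\equiv2\pmod4$ therefore satisfies
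$$A=\tfrac14\,(Z_1+Z_{-1}-Z_i-Z_{-i})\succeq\tfrac14J-\tfrac{\sqrt n}{2}I.$$
Consequently
$$B=\frac1n\Big(I+\frac{2}{\sqrt n}A\Big)\succeq\frac{J}{2n^{3/2}}\succeq0.$$
The matrix $B$ has trace one, and it vanishes on the edges of $G$ because $4\mid w$. Hence $\vartheta(G)\ge\mathbf 1^{\mathsf T}B\mathbf 1\ge\sqrt n/2$, proving (2).

### The Haemers bounds

We exhibit a matrix of small rank that fits $\overline G$ over each field. It must have unit diagonal and vanish on the edges of $G$.

In characteristic two, use $\binom{z-1}{D-1}$. It fits $\overline G$ by (F2).

In any other characteristic, use
$$g(z)=\binom{z/w-1}{D}.$$
Here $g(0)=(-1)^D=1$, and $g(jw)=0$ for $1\le j\le D$. For an odd prime $q$, we have $\binom aD\in\mathbb Z_{(q)}$ whenever $a\in\mathbb Z_{(q)}$. To see this, approximate $a$ by an integer modulo a high power of $q$. So the entries $g(z(x,y))$ can be reduced modulo $q$.

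By (F1), every field $\mathbb F$ therefore satisfies
$$\operatorname{minrk}_{\mathbb F}(\overline G)\le\sum_{i\le d/w}\binom di\le n^{h(1/w)}.$$
The pairs $(x,x)$ form an independent set in $G\boxtimes\overline G$. For $\varphi$ as in (3), it follows that
$$n\le\varphi(G\boxtimes\overline G)\le\varphi(G)\,\varphi(\overline G)\le\varphi(G)\,n^{h(1/w)}.$$
This proves (3).

### Interpolations

Take $w=16$, so that $h(1/w)<1/2$. By (2) and (3), the spectral points in the first two items of Section 1.1 are all at least $\sqrt n/2$ on $G$.

Vrana [13, Theorems 1.1–1.2] associates to each spectral point $\varphi$ a function $F_\varphi(G,P)$ of a graph and a probability distribution on its vertices. This function is isomorphism-invariant and concave in $P$, and $\log\varphi(G)=\max_PF_\varphi(G,P)$. The interpolation $\psi$ of points $\varphi_j$ with convex weights $\lambda_j$ is defined by $F_\psi=\sum_j\lambda_jF_{\varphi_j}$.

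Our graph is vertex-transitive, so every $F_{\varphi_j}(G,\cdot)$ is maximized at the uniform distribution. Hence
$$\psi(G)=\prod_j\varphi_j(G)^{\lambda_j}\ge\sqrt n/2.$$
This inequality passes to pointwise limits. $\blacksquare$

## 4. Proof of Theorem C

Alon's construction, following Frankl and Wilson [6], tests all nonzero residues modulo $p$ in one channel use. This takes a polynomial of degree $p-1$, whose matrix has large rank. We instead test each residue in a separate use of the *same* channel. Each test is then linear, so the channel has small capacity, while the code loses only a factor of about $p$ in rate.

Let $\Gamma_{p,k}$ be the graph on $\{v\in\mathbb F_p^k:v\cdot v\ne0\}$ in which distinct $u,v$ are adjacent when $u\cdot v\ne0$. The standard basis is an independent set. The matrix $\big((u\cdot v)/(u\cdot u)\big)_{u,v}$ fits $\Gamma_{p,k}$ and has rank at most $k$. Hence
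$$\Theta(\Gamma_{p,k})=k.$$

Let $X\subseteq\mathbb Z_{\ge0}^{k-2}$ be a set of vectors with a common squared length $L$, and put
$$\delta(x,y)=L-x\cdot y=\tfrac12\|x-y\|^2.$$
Then $\delta(x,y)\in\{1,\dots,L\}$ for distinct $x,y\in X$.

Every element of $\mathbb F_p$ is a sum of two squares. For each nonzero $c\in\mathbb F_p$, choose $a_c\in\mathbb F_p^2$ with $a_c\cdot a_c=c-L$, and define
$$\phi_{p,c}(x)=(x\bmod p,\ a_c)\in\mathbb F_p^k .$$
Then
$$\phi_{p,c}(x)\cdot\phi_{p,c}(y)=c-\delta(x,y)\quad\text{in }\mathbb F_p.\tag{4.1}$$
Taking $x=y$ shows that $\phi_{p,c}(x)$ is a vertex of $\Gamma_{p,k}$. If $\delta(x,y)\equiv c\pmod p$, the two images are orthogonal, and hence distinct and non-adjacent.

**Lemma 4.1.** Let $S$ be a set of primes whose product exceeds $L$, and put $r=\sum_{p\in S}(p-1)$. Then
$$\Theta\Big(\sum_{p\in S}\Gamma_{p,k}\Big)\ge|X|^{1/r}.$$

*Proof.* Encode $x\in X$ by the word $\big(\phi_{p,c}(x)\big)_{p\in S,\ c\ne0}$, which has length $r$. If $x\ne y$, then $1\le\delta(x,y)\le L$, so some $p\in S$ does not divide $\delta(x,y)$. Let $c$ be its residue modulo $p$. By (4.1), the two words have distinct non-adjacent entries in coordinate $(p,c)$. So these $|X|$ words form an independent set in the $r$th strong power. $\blacksquare$

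*Parts (1) and (2).* Let $L=\lfloor(k-2)/4\rfloor$, and let $X$ consist of all $0/1$ vectors of weight $L$. Then
$$\log|X|=(h(1/4)+o(1))\,k,\qquad h(1/4)=0.811\ldots$$
Let $S$ consist of the $s$ smallest primes exceeding $L^{1/s}$. By the prime number theorem, each is $(1+o(1))(k/4)^{1/s}$. Lemma 4.1 gives
$$\log\Theta\Big(\sum_{p\in S}\Gamma_{p,k}\Big)\ge(h(1/4)-o(1))\,\frac{4^{1/s}}{s}\,k^{1-1/s}.$$
This proves (2). For $s=2$ it also proves the first inequality in (1).

For the strong product, let $S=\{p,q\}$ with $p<q$. Append $q-p$ constant coordinates from $\Gamma_{p,k}$ to every word. This gives an independent set of size $|X|$ in $(\Gamma_{p,k}\boxtimes\Gamma_{q,k})^{\boxtimes(q-1)}$. Since $q=(\tfrac12+o(1))\sqrt k$, the second inequality follows.

*Part (3).* The vectors in $\{0,\dots,k-1\}^{k-2}$ have squared length less than $k^3$. So some set $X$ of at least $k^{k-5}$ of them has a common squared length $L<k^3$.

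Let $S$ be the set of primes up to $4\ln k$. By the prime number theorem, their product is $k^{4+o(1)}>L$, and their sum is $O(\log^2k/\log\log k)$. By Lemma 4.1, the logarithm of the capacity of the union is $\Omega(k\log\log k/\log k)$. This exceeds $k/\log k$ for large $k$. $\blacksquare$

**Example.** Take $k=10^4$, $S=\{47,53\}$ and $L=2490$. The two graphs have capacity $10^4$ each. Their union has capacity at least $\binom{9998}{2490}^{1/98}>2^{82}$.

**Corollary 4.2.** For every spectral point $\varphi$ and every large $k$, some graph $G$ has $\Theta(G)=k$ and $\varphi(G)\ge2^{(1-o(1))k/\log k}$.

*Proof.* Apply $\varphi$ to the union in Theorem C(3). Since $\varphi\ge\Theta$ and $\varphi$ is additive, one of the $O(\log k)$ summands has at least the stated value. $\blacksquare$

## 5. Proof of Theorem D

In the categorical product $\times$, two tuples are adjacent when they are adjacent in every coordinate. In the OR-product, they are adjacent when they are adjacent in some coordinate. The capacity $C(G)$ is the exponential growth rate of the clique numbers of the OR-powers of $G$.

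**The graphs.** Put
$$s=\lceil\log m\rceil,\qquad P=\lceil3s\ln s\rceil,\qquad L=P^2,\qquad k=2L+2.$$
For large $m$, the prime number theorem supplies a set $S$ of $s$ primes in $(P,2P]$. Let $X$ be the set of vectors of weight $L$ in $\{0,1\}^{2L}$, so that $|X|\ge2^L$. We use $\delta$ and $\phi_{p,c}$ from Section 4.

For $1\le c\le L$, let $E_c$ be the graph on $X$ whose edges are the pairs with $\delta(x,y)=c$. For $p\in S$, define
$$A_p=\overline{\Gamma_{p,k}},\qquad B_p=\sum_{1\le j\le L/p}E_{jp},\qquad G_p=A_p+B_p.$$
Our factors are the $s$ graphs $G_p$ and the complete graph $K_m$, which has $C(K_m)=m$.

**The factors have large capacity.** Encode $x\in X$ by the $p-1$ vertices $\phi_{p,c}(x)$ of $A_p$, followed by the copy of $x$ in each $E_{jp}$. These words have length at most $3P$.

Consider distinct $x,y$. If $p\nmid\delta(x,y)$, their words are adjacent in an $A_p$-coordinate by (4.1). Otherwise they are adjacent in a $B_p$-coordinate. Hence
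$$C(G_p)\ge2^{L/(3P)}=2^{P/3}\ge m.$$

**The product has small capacity.** This step is an elementary form of Zeiss's interpolation argument [14, Lemma D.2].

Let $p,q\in S$ be distinct. For $1\le j\le L/p$ we have $j<P<q$, so $q\nmid jp$. By (4.1), $\phi_{q,jp}$ is a homomorphism $E_{jp}\to A_q$. Thus there is a homomorphism $B_p\to A_q$.

The categorical product $F$ of the graphs $G_p$ is a disjoint union of $2^s$ blocks, one for each choice of $A_p$ or $B_p$ for all $p\in S$. Label each block by a prime $p$ for which it uses $B_p$. Give the block that uses only the $A_p$ an arbitrary label from $S$.

For each $q\in S$, the union of the blocks whose label is not $q$ maps homomorphically to $A_q$. On the block that uses only the $A_p$, project to $A_q$. On any other block, labelled $p\ne q$, project to $B_p$ and then use $B_p\to A_q$.

Now let $W$ be a clique in the $r$th OR-power of $F\times K_m$. For each word of $W$, choose a label $q$ that occurs in at most $r/s$ coordinates. Let $I$ be the set of coordinates where it occurs. Group the words by the pair $(q,I)$, which gives at most $s2^r$ groups.

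Within one group, map the coordinates outside $I$ to $A_q$, and project those in $I$ to $K_m$. The image is a clique of the same size in the OR-product of $r-|I|$ copies of $A_q$ and $|I|$ copies of $K_m$. Haemers' bound over $\mathbb F_q$, applied to the complement, shows that this size is at most
$$k^{r-|I|}m^{|I|}\le k^rm^{r/s}\le(2k)^r.$$
Hence $|W|\le s(4k)^r$. Letting $r\to\infty$ gives
$$C(F\times K_m)\le4k=O\big((\log m\,\log\log m)^2\big).\qquad\blacksquare$$

**Remark.** These graphs show that the exponential dependence on $p$ in Proposition 2.3 is necessary. Write $(j,x)$ for the copy of $x$ in $E_{jp}$. The matrix with entry $1-\delta(x,y)/(jp)$ in row $(j,x)$ and column $(j',y)$ fits $\overline{B_p}$. It has rank at most $k$, and we may take $b=1$ because $j<p$. The code above and Proposition 2.3 together give
$$2^{p/4}\le\Theta(\Gamma_{p,k}\boxtimes\overline{B_p})\le2^{O(p\log p)}.$$

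## References

1. N. Alon, *The Shannon capacity of a union*, Combinatorica 18 (1998), 301–310.
2. N. Alon, *Discrete mathematics: methods and challenges*, Proc. ICM 2002, arXiv:math/0212390.
3. R. Beigel and J. Tarui, *On ACC*, Computational Complexity 4 (1994), 350–366.
4. A. Blasiak, *A graph-theoretic approach to network coding*, PhD thesis, Cornell University, 2013.
5. B. Bukh and C. Cox, *On a fractional version of Haemers' bound*, arXiv:1802.00476.
6. P. Frankl and R. M. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981), 357–368.
7. L. Gao, S. Gribling and Y. Li, *On a tracial version of Haemers bound*, arXiv:2107.02567.
8. W. Haemers, *On some problems of Lovász concerning the Shannon capacity of a graph*, IEEE Trans. Inform. Theory 25 (1979), 231–232.
9. Y. Li and J. Zuiddam, *Quantum asymptotic spectra of graphs and non-commutative graphs, and quantum Shannon capacities*, arXiv:1810.00744.
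10. L. Lovász, *On the Shannon capacity of a graph*, IEEE Trans. Inform. Theory 25 (1979), 1–7.
11. N. Mghirbi and S. Douglas, *The Lovász number is not alone: a continuum of Rényi points in the entanglement-assisted spectrum of graphs*, arXiv:2610.20775.
12. C. E. Shannon, *The zero error capacity of a noisy channel*, IRE Trans. Inform. Theory 2 (1956), 8–19.
13. P. Vrana, *Probabilistic refinement of the asymptotic spectrum of graphs*, arXiv:1903.01857.
14. J. A. Zeiss, *Hedetniemi's conjecture for Shannon OR-capacity: counterexamples and asymptotic separation*, arXiv:2610.41977.
15. J. Zuiddam, *The asymptotic spectrum of graphs and the Shannon capacity*, arXiv:1807.00169.
16. *Entanglement-assisted Shannon capacity can be smaller than the Lovász theta function*, arXiv:2612.15316.
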